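\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nn}{\mathrm{n}}
\newcommand{\dg}{\mathrm{a}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sumast}{\sideset{}{^{\ast}}\sum}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Quadratic Weyl Sums with $\GL_3$ Hecke Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove power-saving cancellation for the Hecke eigenvalues of a cusp form on $\SL_3(\Z)$ twisted by $e(\alpha n^2+\beta n)$, uniformly in $\alpha$ and $\beta$. This is the $\GL_3$ analogue of a theorem of Pitt (2001), and it replaces the logarithmic saving known previously. Jutila's circle method, Vorono\"{\i} summation and Poisson summation lead to a bilinear form whose operator norm only recovers the trivial bound. We pass this barrier by applying Cauchy--Schwarz to a small factor of the modulus, which acts on the phase as Weyl differencing. The complete sums that remain are bounded by means of Newton polyhedra. As an application, we obtain cancellation for Hecke eigenvalues summed over the solutions of diagonal quadratic equations.
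\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Main Results}
Let $\pi$ be a Hecke--Maa{\ss} cusp form for $\SL_k(\Z)$ with normalised Hecke eigenvalues $\lambda_\pi(n)$. A classical way to test the randomness of this sequence is to correlate it with polynomial phases. In degree two, the problem is to bound the \emph{quadratic Weyl sum}
\[
\mathcal{Q}_\pi(N,\alpha,\beta)\coloneqq\sum_{n\le N}\lambda_\pi(n)e(\alpha n^2+\beta n)
\]
uniformly in $\alpha,\beta\in\R$, as applications of the circle method require.

On $\GL_2$, a power saving is known. Pitt \cite{Pit01} proves the bound $O(N^{\frac{15}{16}+\epsilon})$ for holomorphic cusp forms, and Liu--Ren \cite{LR12} lower the exponent to $\frac78$. In higher rank, He--Wang \cite{HW21} save a logarithm for arbitrary polynomial phases; see also Jiang--L\"u \cite{JL21}.

For $k=3$, Miller \cite{Mil06} treats linear phases, showing that
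\begin{equation}\label{Miller}
\mathcal{Q}_\pi(N,0,\beta)\ll_{\pi,\epsilon}N^{\frac34+\epsilon}.
\end{equation}
Power savings are also available for the phases $\alpha n^\theta$ with $\alpha$ fixed and $0<\theta<\frac45$ (see \cite{KMS22,KL23} and the references there). Kowalski--Lin--Michel--Sawin \cite{KLMS20} obtain them for trace functions modulo a prime $q$ when $N\ge q^{\frac43+\epsilon}$. These results need the sum to be longer, by a power, than the conductor of the twist. A typical quadratic phase has conductor as large as $N$ itself, and to our knowledge no power saving was known even for $\mathcal{Q}_\pi(N,\sqrt2,0)$. We obtain one for all $\alpha$ and $\beta$.

\begin{theorem}\label{main}
There exists an absolute constant $\delta>0$ such that every Hecke--Maa{\ss} cusp form $\pi$ for $\SL_3(\Z)$ satisfies
\[
\mathcal{Q}_\pi(N,\alpha,\beta)\ll_\pi N^{1-\delta}
\]
uniformly in $\alpha,\beta\in\R$ and $N\ge1$.
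\end{theorem}

The constant $\delta$ is effective but very small, and we do not optimise it. The Ramanujan conjecture is not assumed.

The proof starts from Jutila's circle method \cite{Jut96} with factorable moduli, which Munshi \cite{Mun13} introduced into the $\GL_3$ setting. Cauchy--Schwarz with respect to a factor of the modulus goes back to Heath-Brown \cite{HB78}, and Blomer--Mili\'cevi\'c \cite{BM15} use it for bilinear forms with Kloosterman sums. Further applications of Cauchy--Schwarz to the dual off-diagonal terms, followed by bounds from Newton polyhedra, occur in Aggarwal--Leung--Munshi \cite{ALM22} and Kaneko--Leung \cite{KL23}. What is new here is that the second Cauchy--Schwarz step turns the quadratic phase into a sparse combination of additive characters. This allows us to beat the operator norm of a bilinear form in which both variables run over complete residue systems. Uniformity in $\alpha$ and $\beta$ comes from mixing on congruence quotients of $\SL_2(\R)$.

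\begin{corollary}\label{complete}
Uniformly in integers $a$, $b$ and $q\ge1$, we have
\[
\sum_{n\le q}\lambda_\pi(n)e\Big(\frac{an^2+bn}{q}\Big)\ll_\pi q^{1-\delta}.
\]
\end{corollary}

Section~\ref{applications} gives applications to quadratic equations. Theorem~\ref{main} is deduced from the following smoothed form.

\begin{theorem}\label{smooth}
There exists an absolute constant $\delta_1>0$ such that, for every fixed smooth function $W$ supported on $[1,2]$ and uniformly in $\alpha,\beta\in\R$,
\[
\mathcal{S}\coloneqq\sum_n\lambda_\pi(n)e(\alpha n^2+\beta n)W\Big(\frac nN\Big)\ll_{\pi,W}N^{1-\delta_1}.
\]
\end{theorem}

\subsection{Heuristic Sketch}
The following outline is informal and is not used later. We take $\alpha$ generic, and we disregard weights, coprimality conditions and the smallest powers of $N$.

\subsubsection{Applying the Circle Method}
Rankin--Selberg theory gives $\mathcal{S}\ll N$, so any saving suffices. Write $\mathcal{S}=\int_0^1\Lambda\Theta$, where $\Lambda$ and $\Theta$ are the Fourier series of $\lambda_\pi(n)$ and of the quadratic phase. We sample the integral at fractions with denominators $c=p\ell k\approx\sqrt N$. Here $p\approx P$ and $\ell\approx L$ are primes, $L$ is a large power of $P$, and both are tiny powers of $N$.

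\subsubsection{Vorono\"{\i}, Cauchy--Schwarz and Poisson}
Vorono\"{\i} summation converts $\Lambda(a/c)$ into a sum of about $\sqrt N$ Kloosterman sums. We apply Cauchy--Schwarz in the dual variable and keep $p$ inside, so the diagonal saves a power of $P$. Poisson summation turns the terms $p\ne p'$ into forms of the shape
\[
\mathcal{B}=\sum_{u,u'\bmod\ell}\ \sum_{x,x'\bmod k}\Theta\Big(\frac u\ell+\frac xk\Big)\overline{\Theta\Big(\frac{u'}\ell+\frac{x'}k\Big)}\mathcal{K}_\ell(u,u')\mathcal{K}_k(x,x').
\]
The matrices $\mathcal{K}_\ell/\ell$ and $\mathcal{K}_k/k$ are essentially unitary. This gives $\mathcal{B}\ll N^2$, which corresponds exactly to $\mathcal{S}\ll N$.

\subsubsection{Cauchy--Schwarz Modulo $\ell$}
We remove $\mathcal{K}_\ell$ by Cauchy--Schwarz in $(u,u')$. The sum over $u$ then becomes
\[
\sum_{u\bmod \ell}\Theta\Big(\frac u\ell+\frac xk\Big)\overline{\Theta\Big(\frac u\ell+\frac{x-s}k\Big)}\approx\ell N\sum_{\substack{|h|\le N,\ \ell\mid h\\ \|2\alpha h-s/k\|\le1/N}}\zeta_{h,s}\,e\Big(-\frac{hx}k\Big),\qquad|\zeta_{h,s}|\le1.
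\]
Only $k/\ell$ pairs $(h,s)$ occur. The remaining sum over $(x,x')$ is complete and has square-root cancellation. We find $\mathcal{B}\ll N^2L^{-\frac12}$, which outweighs every loss that is polynomial in $P$.

\section{Conventions}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from the real number $x$ to $\Z$. A star restricts a sum to reduced residues, $S(a,b;c)$ is the Kloosterman sum, and $k_\square$ is the squarefull part of $k$. The exponent $\epsilon>0$ is as small as we please and need not be the same at each occurrence. A quantity is \emph{negligible} if it is $O_A(N^{-A})$ for all $A>0$. Implied constants may depend on $\pi$, on $\epsilon$ and on fixed test functions, but never on $\alpha$ or $\beta$. From now on $\pi$ is a form for $\SL_3(\Z)$, and $N$ is large.

\section{Applications}\label{applications}
In the next statement all variables $x_i$ are positive integers. If the Hecke eigenvalues are replaced by $1$, the natural orders of magnitude are $M^{\frac32}$ and $N^4$.

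\begin{theorem}
With $\delta$ as in Theorem~\ref{main}, we have
\[
\sum_{x_1^2+\dots+x_5^2=M}\lambda_\pi(x_1)\cdots\lambda_\pi(x_5)\ll M^{\frac{3-\delta}2+\epsilon}.
\]
Moreover, uniformly in the integers $m$ and $M$,
\[
\sum_{\substack{x_1,\dots,x_7\le N\\x_1+\dots+x_7=m\\x_1^2+\dots+x_7^2=M}}\lambda_\pi(x_1)\cdots\lambda_\pi(x_7)\ll N^{4-\delta+\epsilon}.
\]
\end{theorem}

\begin{proof}
The equation $x^2+y^2=M$ has $O(N^\epsilon)$ solutions with $x,y\le N$. So does the system $x+y+z=m$, $x^2+y^2+z^2=M$ with $x,y,z\le N$, because it implies $(2x-y-z)^2+3(y-z)^2=6M-2m^2$. Parseval, Cauchy--Schwarz and \eqref{RS} below give
\[
\int_0^1|\mathcal{Q}_\pi(N,\alpha,0)|^4\,d\alpha\ll N^{2+\epsilon},\qquad\int_0^1\!\!\int_0^1|\mathcal{Q}_\pi(N,\alpha,\beta)|^6\,d\alpha\,d\beta\ll N^{3+\epsilon}.
\]
The two sums are Fourier coefficients of $\mathcal{Q}_\pi(\sqrt M,\alpha,0)^5$ and $\mathcal{Q}_\pi(N,\alpha,\beta)^7$. In each case we bound one factor by Theorem~\ref{main}.
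\end{proof}

\section{Arithmetic Preliminaries}

\subsection{Circle Method}
Fix a smooth function $\omega\ge0$ supported on $[-1,1]$ with $\int\omega=1$.

\begin{lemma}[Jutila \cite{Jut96}]\label{Jutila}
Let $0\le\varrho(c)\ll1$ be supported on $1\le c\le2C\le N$, and suppose that $\mathcal{L}\coloneqq\sum_c\varrho(c)\phi(c)>0$. Then the $1$-periodic function
\begin{equation}\label{I}
I(\xi)\coloneqq\frac N{\mathcal{L}}\sum_c\varrho(c)\sum_{\substack{a\in\Z\\(a,c)=1}}\omega\Big(N\Big(\xi-\frac ac\Big)\Big)
\end{equation}
satisfies $\int_0^1|1-I|^2\ll C^2N^{1+\epsilon}\mathcal{L}^{-2}$.
\end{lemma}

\begin{proof}
The $j$-th Fourier coefficient of $I$ is $\mathcal{L}^{-1}\widehat\omega(j/N)\sum_c\varrho(c)S(j,0;c)$. It equals $1$ for $j=0$ and is $O(\mathcal{L}^{-1}C\tau(|j|)|\widehat\omega(j/N)|)$ otherwise. Now use Parseval.
\end{proof}

\subsection{Quadratic Phases}
We define the \emph{conductor} of $\alpha$ at scale $N$ by
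\[
Q\coloneqq\min_{q\ge1,\ a_*\in\Z}\max\{q,\,N^2|q\alpha-a_*|\}.
\]
Dirichlet's theorem gives $1\le Q\le N$. Fix a pair $(a_*,q)$ attaining the minimum; it is necessarily coprime. Put $T\coloneqq N^\epsilon Q/q$, where this particular $\epsilon$ is kept fixed, and set
\[
F(n)\coloneqq e(\alpha n^2+\beta n)W\Big(\frac nN\Big),\qquad\Theta(\xi)\coloneqq\sum_nF(n)e(-n\xi).
\]

\begin{lemma}\label{theta}
Up to a negligible error,
\[
|\Theta(\xi)|^2\ll\frac{N^{2+\epsilon}}Q\,\#\Big\{b\in\Z:\Big|\xi-\beta-\frac bq\Big|\le\frac TN\Big\},
\]
and the cardinality on the right is $O(N^\epsilon)$.
\end{lemma}

\begin{proof}
Let $\theta=\alpha-a_*/q$, so that $Q/q=\max\{1,N^2|\theta|\}$. The evaluation of Gauss sums gives $e(a_*n^2/q)=\sum_{b\bmod q}g_be(bn/q)$ with $|g_b|\le\sqrt{2/q}$. By Poisson summation,
\[
\Theta(\xi)=N\sum_{b\in\Z}g_b\int W(y)e\Big(\theta N^2y^2+N\Big(\beta+\frac bq-\xi\Big)y\Big)dy.
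\]
Each integral is $O(\sqrt{q/Q})$ by the second derivative test. Integration by parts shows that the $b$ outside the stated range contribute negligibly. At most $1+2qT/N\ll N^\epsilon$ values remain.
\end{proof}

\begin{lemma}\label{Bohr}
For $R\ge1$, there are $O(R^2+RN/Q)$ integers $j$ with $|j|\le RN$ and $\|j\alpha\|\le R/N$.
\end{lemma}

\begin{proof}
The lattice $\{(j/N,N(j\alpha-i)):i,j\in\Z\}$ has covolume $1$, and its first minimum in the supremum norm is $Q/N\le1$. Hence it has $O((1+RN/Q)(1+RQ/N))$ points in $[-R,R]^2$.
\end{proof}

\section{Automorphic Preliminaries}

\subsection{Hecke Eigenvalues}
Let $\lambda_\pi(m,d)$ be the Fourier coefficients of $\pi$, with $\lambda_\pi(n)=\lambda_\pi(1,n)$. Rankin--Selberg theory and the Hecke relations give (see \cite[Corollary~5.2]{KL23})
\begin{equation}\label{RS}
\sum_{m\le M}\sum_{d\le D}|\lambda_\pi(m,d)|^2\ll(MD)^{1+\epsilon}.
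\end{equation}
Thus $\mathcal{A}(d)\coloneqq\sum_{m\le N^3}|\lambda_\pi(m,d)|^2/m$ satisfies
\begin{equation}\label{RS2}
\sum_{d\le D}\mathcal{A}(d)\ll DN^\epsilon\qquad(1\le D\le N).
\end{equation}

\subsection{$\GL_3$ Vorono\"{\i} Summation}
Let $(a,c)=1$, and let $h\in C_c^\infty(\R_+)$ have Mellin transform $\widetilde h$. The formula of Miller--Schmid \cite{MS06} (see also \cite{GL06}) reads
\[
\sum_n\lambda_\pi(n)e\Big(\frac{an}c\Big)h(n)=c\sum_\pm\sum_{d\mid c}\sum_{m\ge1}\frac{\lambda_\pi(m,d)}{md}S\Big(\bar a,\pm m;\frac cd\Big)\int_{(\sigma)}\Big(\frac{d^2m}{c^3}\Big)^{-s}\gamma_\pm(s)\widetilde h(-s)\frac{ds}{2\pi i}
\]
for any $\sigma\ge-\frac12$. The factors $\gamma_\pm$ depend only on $\pi$. They are holomorphic for $\operatorname{Re}s\ge-\frac12$, since the Langlands parameters have real parts in $(-\frac12,\frac12)$, and they satisfy $\gamma_\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma+\frac32}$.

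Fix $V\in C_c^\infty(\R_+)$ with $V=1$ on $[1,2]$, and put
\[
\Lambda(\xi)\coloneqq\sum_n\lambda_\pi(n)V\Big(\frac nN\Big)e(n\xi),\qquad V_\eta(t)\coloneqq\int_0^\infty V(y)e(N\eta y)y^{-\frac12-it}\,dy.
\]

\begin{lemma}\label{Voronoi}
Let $(a,c)=1$, $B\ge1$, $cB\le N$, $|\eta|\le B/N$ and $N^{\epsilon-1}(cB)^3\le M\le N^3$. Up to a negligible error,
\[
\Lambda\Big(\frac ac+\eta\Big)=\sqrt N\sum_\pm\int_\R V_\eta(t)g_\pm(t)c^{3it}\Lambda_\pm^*\Big(\frac ac,t\Big)dt.
\]
Here $g_\pm(t)\ll1$ is independent of $a$, $c$ and $\eta$, and
\[
\Lambda_\pm^*\Big(\frac ac,t\Big)\coloneqq\frac1{\sqrt c}\sum_{d\mid c}\sum_{m\le M/d^2}\lambda_{d,t}(m)S\Big(\bar a,\pm m;\frac cd\Big),\qquad\lambda_{d,t}(m)\coloneqq\frac{\lambda_\pi(m,d)}{\sqrt m\,(d^2m)^{it}}.
\]
\end{lemma}

\begin{proof}
Take $h(x)=V(x/N)e(\eta x)$. Integration by parts gives $\widetilde h(-\sigma-it)\ll N^{-\sigma}(1+|t|/B)^{-A}$ for every $A$. Choosing $\sigma$ large shows that the terms with $d^2m>M$ are negligible. In the other terms choose $\sigma=-\frac12$, and put $g_\pm(t)=\gamma_\pm(-\frac12+it)N^{-it}/2\pi$.
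\end{proof}

Let $d\mid c$. Opening the Kloosterman sum and applying Parseval twice, we see that arbitrary complex numbers $u(a)$ satisfy
\begin{equation}\label{orth}
\sum_{m\bmod c/d}\bigg|\sumast_{a\bmod c}u(a)S\Big(\bar a,m;\frac cd\Big)\bigg|^2=\frac cd\sumast_{z\bmod c/d}\bigg|\sumast_{a\bmod c}u(a)e\Big(\frac{d\bar a\bar z}c\Big)\bigg|^2\le\frac{c^2}d\sumast_{a\bmod c}|u(a)|^2.
\end{equation}

\begin{lemma}\label{arcs}
If $c,B\ge1$ and $cB\le N$, then
\[
\sum_{a\bmod c}\int_{|\eta|\le B/N}\Big|\Lambda\Big(\frac ac+\eta\Big)\Big|^2d\eta\ll N^\epsilon\Big(cB+\frac{(cB)^3}N\Big).
\]
\end{lemma}

\begin{proof}
After summing over the divisors of $c$, we may assume $(a,c)=1$. Apply Lemma~\ref{Voronoi} with $M=N^{\epsilon-1}(cB)^3$. The range $|t|>N^\epsilon B$ is negligible. Plancherel's theorem for the Fourier and Mellin transforms gives
\[
N\int_\R\Big|\int V_\eta(t)g(t)\,dt\Big|^2d\eta\ll\int|g(t)|^2dt
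\]
for any compactly supported $g\in L^2(\R)$. Combining this with the dual form of \eqref{orth}, we bound our quantity, up to a negligible error, by
\[
N^\epsilon\sum_{d\mid c}\frac cd\sum_{j\bmod c/d}\int_{|t|\le N^\epsilon B}\bigg|\sum_{\substack{m\le M/d^2\\m\equiv j\bmod c/d}}\lambda_{d,t}(m)\bigg|^2dt.
\]
Within a residue class, the number $\log m$ is separated from the others by $\gg\min\{1,c/(dm)\}$. The mean value theorem of Montgomery--Vaughan \cite{MV74} therefore yields the bound
\[
N^\epsilon\sum_{d\mid c}\sum_{m\le M/d^2}\Big(\frac{cB}{dm}+1\Big)|\lambda_\pi(m,d)|^2\ll N^\epsilon(cB+M),
\]
by \eqref{RS} and a dyadic subdivision.
\end{proof}

\subsection{Hecke Translates of Horocycles}
Let $G=\SL_2(\R)$, $\nn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\dg(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. For $z$ in the upper half-plane, put $\hgt(z)=\max_{\gamma\in\SL_2(\Z)}\operatorname{Im}\gamma z\ge\frac{\sqrt3}2$. For $(q,D)=1$, the normalised Hecke operator on $\Gamma_0(D)\backslash G$ is
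\[
\mathbf{T}_q\Psi(g)=\frac1{\sigma_1(q)}\sum_{q_1q_2=q}\ \sum_{b\bmod q_2}\Psi\left(\frac1{\sqrt q}\begin{pmatrix}q_1&b\\0&q_2\end{pmatrix}g\right).
\]
Write $\mathbf{S}(\Psi)=\|\Psi\|_2+\|\partial\Psi\|_2$, where $\partial$ generates $\mathrm{SO}(2)$ and the norms come from a fixed Haar measure on $G$. The Kim--Sarnak exponent $\frac7{64}<\frac18$ \cite{Kim03} has the following standard consequences (cf.\ \cite[\S9.1]{Ven10}). If $\Psi_1$ has mean zero and $T\ge1$, then
\begin{equation}\label{mixing}
\mathbf{S}(\mathbf{T}_q\Psi_1)\ll q^{-\frac38}\mathbf{S}(\Psi_1),\qquad\langle\Psi_1(\cdot\,\dg(T^{-1})),\Psi_2\rangle\ll T^{-\frac38}\mathbf{S}(\Psi_1)\mathbf{S}(\Psi_2),
\end{equation}
with absolute implied constants.

\begin{lemma}\label{equidistribution}
Fix $\varphi\in C_c^\infty(\R)$. Let $\Psi$ be a smooth function on $\Gamma_0(D)\backslash G$ with mean $\mu(\Psi)$. Suppose that $\Psi$ and its first derivatives along a fixed basis of left-invariant vector fields are bounded by $1$. Let $(q,D)=1$, $T\ge1$ and $g=\nn(x)\dg(y)$, and assume that $\hgt(x+iy)\le(qT)^{\frac23}$. Then
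\[
\int\varphi(t)\,\mathbf{T}_q\Psi\big(g\nn(t)\dg(T^{-1})\big)dt=\mu(\Psi)\int\varphi+O\big(D(qT)^{-\frac1{96}}\big).
\]
\end{lemma}

\begin{proof}
We use the usual thickening argument, as in \cite{Ven10}. We may assume $\mu(\Psi)=0$. Let $H$ be the group of lower triangular matrices in $G$ with positive diagonal. In the coordinates $\nn(t)h$, Haar measure is $dt\,dh$, where $dh$ is a right Haar measure on $H$. Choose a smooth function $\chi\ge0$ on $H$ of integral $1$, supported within distance $\Delta\le1$ of the identity, such that $\psi(\nn(t)h)\coloneqq\varphi(t)\chi(h)$ and its first derivatives are $O(\Delta^{-3})$.

For $h$ in the support of $\chi$, the element $\dg(T)h\dg(T^{-1})$ is within $O(\Delta)$ of the identity. Hence our integral is
\[
\int_G\psi(g')\,\mathbf{T}_q\Psi\big(gg'\dg(T^{-1})\big)dg'+O(\Delta).
\]
By unfolding, this is the integral over $\Gamma_0(D)\backslash G$ of $\mathbf{T}_q\Psi(\cdot\,\dg(T^{-1}))$ against $\psi^*(g')=\sum_{\gamma\in\Gamma_0(D)}\psi(g^{-1}\gamma g')$. The last sum has $O(\hgt(x+iy))$ nonzero terms at each point, so $\mathbf{S}(\psi^*)\ll\Delta^{-3}(qT)^{\frac13}$. Also $\mathbf{S}(\Psi)\ll D$. By \eqref{mixing} the total is $O(\Delta+\Delta^{-3}D(qT)^{-\frac1{24}})$, and we take $\Delta=(qT)^{-\frac1{96}}$.
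\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Smoothing}
For $n\ge1$, the indicator function of $n\le N$ equals $\int_0^1e(n\theta)\sum_{j\le N}e(-j\theta)\,d\theta$. The inner sum has $L^1$ norm $O(\log N)$, and $e(n\theta)$ merely shifts $\beta$. A smooth partition of unity thus reduces Theorem~\ref{main} to Theorem~\ref{smooth}, with any $\delta<\min\{\delta_1,1\}$. We have
\[
\mathcal{S}=\int_0^1\Lambda(\xi)\Theta(\xi)\,d\xi,\qquad\int_0^1|\Lambda|^2\ll N^{1+\epsilon},\qquad\int_0^1|\Theta|^2\ll N.
\]

\subsection{Major Arcs}\label{major}
Put $y=qT/N=N^{\epsilon-1}Q$ and $Y=\hgt(q\beta+iy)$. Suppose first that $Q\le N^{\frac3{10}}$ or $Y>Q^{\frac23}$. In both cases $Y>y$, so there are integers $u$ and $v\ge1$ with
\[
\frac1Y=\frac{(vq\beta-u)^2}y+v^2y.
\]
In particular $Y\le1/y\le N/Q$. If $Y>Q^{\frac23}$, this forces $Q<N^{\frac35}$. In both cases, therefore, $Q/Y\ll N^{\frac3{10}}$.

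If $|\xi-\beta-b/q|\le T/N$, then
\[
|qv\xi-(u+bv)|\le|vq\beta-u|+vy\le2\sqrt{y/Y}.
\]
Set $c=qv$ and $B=2N\sqrt{y/Y}/c$. Then $B\ge2T$ and $cB\ll N^{\frac{13}{20}+\epsilon}$. By Lemma~\ref{theta}, the function $\Theta$ is negligible outside the arcs $|\xi-a/c|\le B/N$. Cauchy--Schwarz and Lemma~\ref{arcs} give
\begin{equation}\label{majorbound}
\mathcal{S}\ll N^{\frac{39}{40}+\epsilon}.
\end{equation}
From now on we assume that
\begin{equation}\label{minor}
Q>N^{\frac3{10}},\qquad Y\le Q^{\frac23}.
\end{equation}

\subsection{Applying the Circle Method}
Let $A_0\ge9$ be a large absolute constant, and let $\kappa>0$ be sufficiently small in terms of $A_0$. We take $\epsilon$ small in terms of $\kappa$, and set
\[
X=N^\kappa,\quad C=X\sqrt N,\quad P=X^4,\quad L=X^{A_0},\quad K=\frac C{PL},\quad M=N^\epsilon X^2C.
\]
\emph{The exponents in $X^{O(1)}$ and $L^{O(1)}$ below do not depend on $A_0$ or $\kappa$.}

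The letters $p\in[P,2P]$ and $\ell\in[L,2L]$ denote primes not dividing $q$. Fix a nonzero smooth function $w\colon\R\to[0,1]$ supported on $[1,2]$, and define $I$ by \eqref{I} with
\[
\varrho(c)=w(c/C)\,\#\{(p,\ell,k):p\ell k=c\}.
\]
Then $\varrho(c)\ll1$ and $C^2N^{-\epsilon}\ll\mathcal{L}\ll C^2$. Only $k\in[K/4,2K]$ occur. Lemma~\ref{Jutila} gives $\int_0^1|1-I|^2\ll N^\epsilon X^{-2}$. We need the same estimate with respect to the weight $|\Theta|^2$, which may be far from uniform.

\begin{lemma}\label{variance}
Under \eqref{minor}, we have $\int_0^1|1-I|^2|\Theta|^2\ll N^{1+\epsilon}X^{-2}$.
\end{lemma}

\begin{proof}
Let $\psi(u,v)=w(u/X)\omega(v/u)$ for $u>0$, and $\psi(u,v)=0$ otherwise. For $g\in G$, define
\[
E_{p\ell}(g)=\sum_{\substack{(c,a)=1\\p\ell\mid c}}\psi\big((c,-a)g\big),\qquad\Phi=\Big(1-\frac N{\mathcal{L}}\sum_{p,\ell}E_{p\ell}\Big)^2.
\]
Then $\Phi(\nn(\xi)\dg(N^{-1}))=|1-I(\xi)|^2$. The function $E_{p\ell}$ is left invariant under $\Gamma_0(p\ell)$. A lattice of covolume $1$ has $O(X^2)$ primitive vectors of length $O(X)$, and $\psi$ is the dilate by $X$ of a fixed test function. Hence $E_{p\ell}$ and its first derivatives are $O(X^2)$. It follows that $\Phi$ is a linear combination, with coefficients of total size $L^{O(1)}$, of functions as in Lemma~\ref{equidistribution} whose levels are at most $L^{O(1)}$ and coprime to $q$.

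Fix $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]$. Apply Lemma~\ref{equidistribution} termwise with the parameters $(q,T,g)$ replaced by $(1,N,1)$. Comparing the result with Lemma~\ref{Jutila}, we obtain
\[
\mu(\Phi)\ll N^\epsilon X^{-2}+L^{O(1)}N^{-\frac1{96}}\ll N^\epsilon X^{-2}.
\]
Now take $g=\nn(q\beta)\dg(y)$, and note that
\[
\frac1{\sqrt q}\begin{pmatrix}1&b\\0&q\end{pmatrix}g\,\nn(t)\dg(T^{-1})=\nn\Big(\beta+\frac bq+\frac{tT}N\Big)\dg(N^{-1}).
\]
Lemma~\ref{theta} and the positivity of $\Phi$ show that, up to a negligible error,
\begin{align*}
\int_0^1|1-I|^2|\Theta|^2&\ll\frac{N^{1+\epsilon}}q\sum_{b\bmod q}\int\varphi(t)\Big|1-I\Big(\beta+\frac bq+\frac{tT}N\Big)\Big|^2dt\\
&\ll N^{1+\epsilon}\int\varphi(t)\,\mathbf{T}_q\Phi\big(g\nn(t)\dg(T^{-1})\big)dt.
\end{align*}
By \eqref{minor}, Lemma~\ref{equidistribution} applies again. The last integral is $O(\mu(\Phi)+L^{O(1)}Q^{-\frac1{96}})$, which is $O(N^\epsilon X^{-2})$.
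\end{proof}

Cauchy--Schwarz and Lemma~\ref{variance} give
\begin{equation}\label{approx}
\mathcal{S}=\int_0^1I\Lambda\Theta+O(N^{1+\epsilon}X^{-1}),\qquad\int_0^1I|\Theta|^2\ll N.
\end{equation}
Let $\nu$ be the probability measure $N\omega(N\eta)\,d\eta$. With $c=p\ell k$, put
\[
\mathcal{E}_c(\eta)=\sumast_{a\bmod c}\Big|\Theta\Big(\frac ac+\eta\Big)\Big|^2,\qquad\mathcal{E}(\eta)=\sum_{p,\ell,k}w\Big(\frac cC\Big)\mathcal{E}_c(\eta).
\]
The second estimate in \eqref{approx} says that
\begin{equation}\label{energy}
\int\mathcal{E}\,d\nu\ll C^2N.
\end{equation}

\subsection{Admissible Moduli}
For $Z\ge1$, define
\[
\mathcal{H}_Z(\ell,k)\coloneqq\Big\{(h,s)\in\ell\Z\times\Z/k\Z:\ |h|\le N,\ \Big\|2\alpha h-\frac sk\Big\|\le\frac XN,\ (s,k)\ge Z\Big\}.
\]
We call $(\ell,k)$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $\ell\nmid k$, $k_\square\le P^2$ and $(k,q)\le P$,
\end{enumerate}
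and if, in the case $Q>N^{\frac23}$, we also have that
\begin{enumerate}
\item[(b)] distinct elements of $\mathcal{H}_1(\ell,k)$ remain distinct modulo $k$;
\item[(c)] $|\mathcal{H}_Z(\ell,k)|\le P^2K/(LZ)$ for $Z=1$ and for $Z=L^{\frac14}$.
\end{enumerate}

\begin{lemma}\label{admissible}
The number of inadmissible pairs $(\ell,k)$ with $K/4\le k\le2K$ is $O(N^\epsilon KL/P)$.
\end{lemma}

\begin{proof}
Condition (a) excludes $O(N^\epsilon K/P)$ values of $k$ for each $\ell$. Now let $Q>N^{\frac23}$. If (b) fails, then $k$ divides an integer $j$ with $0<|j|\le2N$ and $\|2\alpha j\|\le2X/N$. By Lemma~\ref{Bohr} and the divisor bound, this excludes $O(X^2N^{\frac13+\epsilon})=O(K/P)$ values of $k$.

Consider (c). Since $2X/N<1/k$, the residue $s$ is determined by $h$ and $k$. The terms with $h=0$ therefore contribute $O(KL)$ to $\sum_{\ell,k}|\mathcal{H}_Z(\ell,k)|$. For $h\ne0$, write $g=(s,k)$ and $j=2hk/g$. Then
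\[
0<|j|\le\frac{4KN}g,\qquad\|j\alpha\|\le\frac{2KX}{gN}.
\]
Given $g$ and $j$, there are $O(N^\epsilon)$ possibilities for $(h,k,\ell)$, because $h$, $k/g$ and $\ell$ all divide $j$. Lemma~\ref{Bohr} with $R=4KX/g$ yields
\[
\sum_{\ell,k}|\mathcal{H}_Z(\ell,k)|\ll KL+N^\epsilon X^2\sum_{Z\le g\le2K}\Big(\frac{K^2}{g^2}+\frac{KN^{\frac13}}g\Big)\ll\frac{N^\epsilon X^2K^2}Z
\]
for $Z\le L$. Hence (c) fails for $O(N^\epsilon X^2KL/P^2)$ pairs.
\end{proof}

\subsection{Vorono\"{\i} Summation}
We insert \eqref{I} into \eqref{approx} and apply Lemma~\ref{Voronoi} with $B=1$. Since $V_\eta(t)\ll(1+|t|)^{-2}$ on the support of $\nu$, we obtain
\begin{equation}\label{SR}
\mathcal{S}\ll\frac{N^{1+\epsilon}}X+\frac{N^{\frac12+\epsilon}}{C^2}\int\sup_{t,\pm}|\mathcal{R}|\,d\nu(\eta),
\end{equation}
where
\begin{align*}
\mathcal{R}&\coloneqq\sum_{p,\ell,k}w\Big(\frac cC\Big)c^{3it}\sum_{d\mid c}\sum_{m\le M/d^2}\lambda_{d,t}(m)\mathcal{W}_{c,d}(m),\\
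\mathcal{W}_{c,d}(m)&\coloneqq\frac1{\sqrt c}\sumast_{a\bmod c}\Theta\Big(\frac ac+\eta\Big)S\Big(\bar a,\pm m;\frac cd\Big).
\end{align*}
We fix $\eta$, $t$ and the sign, and estimate $\mathcal{R}$.

\subsection{Cauchy--Schwarz and Lengthening in $m$}
Fix an even Schwartz function $U\ge0$ such that $U\ge1$ on $[-1,1]$ and $\widehat U$ is supported on $[-1,1]$. For $d^2\le M$, it follows from \eqref{orth} that
\begin{equation}\label{diagonal}
\sum_{m\in\Z}U\Big(\frac{d^2m}M\Big)|\mathcal{W}_{c,d}(m)|^2\ll\Big(\frac cd+\frac M{d^2}\Big)\mathcal{E}_c\ll\frac Md\,\mathcal{E}_c.
\end{equation}
By Cauchy--Schwarz, first in $m$ and then in the remaining variables, any set $\mathcal{X}$ of quadruples $(p,\ell,k,d)$ contributes to $\mathcal{R}$ at most
\[
\ll\sum_{\mathcal{X}}w\Big(\frac cC\Big)\Big(\frac{\mathcal{A}(d)M\mathcal{E}_c}d\Big)^{\frac12}\ll N^\epsilon(M\mathcal{E})^{\frac12}\bigg(\sum_{\mathcal{X}}\frac{\mathcal{A}(d)}d\bigg)^{\frac12}.
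\]
Let $\mathcal{X}$ consist of the quadruples for which $d\ge P$, or $p\mid k$, or $(\ell,k)$ is inadmissible. By \eqref{RS2}, those with $d\ge P$ contribute $O(C\sum_{P\le d\le2C}\mathcal{A}(d)d^{-2})=O(N^\epsilon C/P)$ to the last sum. The others arise from $O(N^\epsilon C/P)$ triples $(p,\ell,k)$ by Lemma~\ref{admissible}, and each triple contributes $O(N^\epsilon)$. Thus $\mathcal{X}$ contributes $O(N^\epsilon(CM\mathcal{E}/P)^{\frac12})$ to $\mathcal{R}$.

In the remaining terms $d<P$, and hence $d\mid k$. For fixed $(\ell,k,d)$ we apply Cauchy--Schwarz in $m$, keeping $p$ inside the square and extending $m$ to $\Z$ with the weight $U$. By \eqref{diagonal}, these terms contribute
\[
\ll\mathcal{A}(d)^{\frac12}\bigg(\frac Md\sum_pw\Big(\frac cC\Big)\mathcal{E}_c+P^2\max|\mathcal{O}|\bigg)^{\frac12}.
\]
Here
\[
\mathcal{O}\coloneqq\sum_{m\in\Z}U\Big(\frac{d^2m}M\Big)\mathcal{W}_{c,d}(m)\overline{\mathcal{W}_{c',d}(m)},
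\]
and the maximum is over $c=p\ell k$ and $c'=p'\ell k$ in $[C,2C]$ with $p\ne p'$ and $(pp',k)=1$. There are $O(C/P)$ pairs $(\ell,k)$. Summing over $(\ell,k,d)$ by Cauchy--Schwarz and \eqref{RS2}, we arrive at
\begin{equation}\label{RO}
\mathcal{R}\ll N^\epsilon\Big(\frac{CM\mathcal{E}}P\Big)^{\frac12}+X^{O(1)}C\max|\mathcal{O}|^{\frac12},
\end{equation}
where the maximum now also runs over admissible $(\ell,k)$ and over $d\mid k$ with $d<P$.

\subsection{Poisson Summation in $m$}
Let $c_0=\ell k/d$. Opening the Kloosterman sums and applying Poisson summation gives
\[
\mathcal{O}=\frac M{d^2\sqrt{cc'}}\sum_{r\in\Z}\widehat U\Big(\frac{Mr}{d^2pp'c_0}\Big)\sumast_{a\bmod c}\ \sumast_{a'\bmod c'}\Theta\Big(\frac ac+\eta\Big)\overline{\Theta\Big(\frac{a'}{c'}+\eta\Big)}\mathcal{C}(a,a'),
\]
where
\[
\mathcal{C}(a,a')\coloneqq\mathop{\sumast_{z\bmod pc_0}\ \sumast_{z'\bmod p'c_0}}_{zp'-z'p\equiv r\bmod pp'c_0}e\Big(\frac{\overline{az}}{pc_0}-\frac{\overline{a'z'}}{p'c_0}\Big).
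\]
The congruence forces $p\nmid r$, so $r\ne0$. The support of $\widehat U$ gives $|r|\le dp'c/M\le P^2<\ell$. Write
\[
\frac ac\equiv\frac{a_0}p+\frac u\ell+\frac xk,\qquad\frac{a'}{c'}\equiv\frac{a_0'}{p'}+\frac{u'}\ell+\frac{x'}k\pmod1.
\]
The residues $z\bmod p$ and $z'\bmod p'$ are determined by $r$. By the Chinese remainder theorem, $\mathcal{C}(a,a')$ is therefore the product of a function of $(a_0,a_0')$ bounded by $1$ and of
\[
\mathcal{K}_\ell(u,u')\mathcal{K}_k(x,x'),\qquad\mathcal{K}_k=\prod_{\varpi^j\|k}\mathcal{K}_{\varpi^j}.
\]
Each local factor $\mathcal{K}_{\varpi^j}$ depends on its arguments modulo $\varpi^j$ and is bounded by $\varpi^j$. We extend it by zero to arguments that are not units.

If the prime $\varpi$ exactly divides $\ell k$ and $\varpi\nmid dr$, then the substitutions $z\mapsto r\overline{p'}z$ and $z'\mapsto r\bar pz'$ put $\mathcal{K}_\varpi$ in the form \eqref{kernel}. This applies to $\varpi=\ell$. The product of the prime powers $\varpi^j\|k$ to which it does not apply is at most $k_\square d|r|\le P^5$. We use trivial bounds at these prime powers and Lemma~\ref{character} elsewhere. This gives
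\begin{equation}\label{K1}
\mathcal{K}_\ell(u,u')\ll\sqrt\ell,\qquad\mathcal{K}_k(x,x')\ll X^{O(1)}\sqrt k,\qquad\|\mathcal{K}_k\|_{\mathrm{op}}\ll X^{O(1)}k,
\end{equation}
and, for all integers $s,s',h,h'$,
\begin{equation}\label{K2}
\sum_{x,x'\bmod k}\mathcal{K}_k(x,x')\overline{\mathcal{K}_k(x-s,x'-s')}\,e\Big(\frac{hx+h'x'}k\Big)\ll X^{O(1)}k^2(s,k)(s',k).
\end{equation}
Summing trivially over $r$, $a_0$ and $a_0'$, we obtain
\begin{equation}\label{OB}
\mathcal{O}\ll X^{O(1)}\max_{r}\sup_{\xi,\xi'\in\R}|\mathcal{B}|,
\end{equation}
where
\[
\mathcal{B}\coloneqq\sum_{u,u'\bmod\ell}\ \sum_{x,x'\bmod k}\Theta\Big(\xi+\frac u\ell+\frac xk\Big)\overline{\Theta\Big(\xi'+\frac{u'}\ell+\frac{x'}k\Big)}\mathcal{K}_\ell(u,u')\mathcal{K}_k(x,x').
\]
The next two subsections prove that
\begin{equation}\label{Bbound}
\mathcal{B}\ll X^{O(1)}N^2L^{-\frac1{16}}.
\end{equation}

\subsection{Small Conductors}
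Suppose that $Q\le N^{\frac23}$. By Lemma~\ref{theta}, the value $\Theta(\xi+j/(\ell k))$ is $O(N^{1+\epsilon}Q^{-\frac12})$, and it is negligible unless $\|q(\xi-\beta)+qj/(\ell k)\|\le qT/N$. By (a), the number of such $j\bmod\ell k$ is
\[
\ll(q,\ell k)+\frac{\ell kqT}N\ll X^{O(1)}\Big(1+\frac Q{\sqrt N}\Big).
\]
The pointwise bounds in \eqref{K1}, together with $Q>N^{\frac3{10}}$, give
\[
\mathcal{B}\ll X^{O(1)}N^{\frac14}\Big(\frac{N^2}Q+NQ\Big)\ll X^{O(1)}N^{\frac{39}{20}}.
\]
This implies \eqref{Bbound}, since $\kappa$ is small.

\subsection{Cauchy--Schwarz Modulo $\ell$}
Now suppose that $Q>N^{\frac23}$. We apply Cauchy--Schwarz in $(u,u')$, using $\sum_{u,u'}|\mathcal{K}_\ell(u,u')|^2\ll L^3$. Opening the square yields
\begin{equation}\label{CS}
|\mathcal{B}|^2\ll L^3\,[\rho,\rho'],
\end{equation}
where
\begin{align*}
[\rho,\rho']&\coloneqq\sum_{x,s,x',s'\bmod k}\rho(x,s)\overline{\rho'(x',s')}\,\mathcal{K}_k(x,x')\overline{\mathcal{K}_k(x-s,x'-s')},\\
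\rho(x,s)&\coloneqq\sum_{u\bmod\ell}\Theta\Big(\xi+\frac u\ell+\frac xk\Big)\overline{\Theta\Big(\xi+\frac u\ell+\frac{x-s}k\Big)},
\end{align*}
and $\rho'$ is defined in the same way with $\xi'$. In the coordinates $(x,x-s)$, the form $[\cdot,\cdot]$ has the matrix $\mathcal{K}_k\otimes\overline{\mathcal{K}_k}$. Hence \eqref{K1} gives, for any two functions $f,f'$ on $(\Z/k\Z)^2$,
\begin{equation}\label{L2}
[f,f']\ll X^{O(1)}K^2\|f\|_2\|f'\|_2.
\end{equation}

Inserting the definition of $\Theta$ and executing the sum over $u$, we find that
\[
\rho(x,s)=\ell\sum_{\ell\mid h}\mathcal{D}(h,s)e\Big(-\frac{hx}k\Big),\qquad\mathcal{D}(h,s)\coloneqq e(-h\xi)\sum_nF(n+h)\overline{F(n)}e\Big(-\frac{ns}k\Big).
\]
The summand in $\mathcal{D}(h,s)$ is a constant of modulus one times
\[
W\Big(\frac{n+h}N\Big)\overline{W\Big(\frac nN\Big)}e\Big(\Big(2\alpha h-\frac sk\Big)n\Big).
\]
Thus $\mathcal{D}(h,s)\ll N$, and it vanishes for $|h|>N$. By Poisson summation it is negligible unless $(h,s)\in\mathcal{H}_1$.

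Put $Z=L^{\frac14}$. Up to a negligible error we may write $\rho=\rho_1+\rho_2$, where $\rho_1$ collects the pairs $(h,s)\in\mathcal{H}_1\setminus\mathcal{H}_Z$ and $\rho_2$ the pairs in $\mathcal{H}_Z$. We split $\rho'$ in the same way. Every pair in $\rho_1$ and $\rho_1'$ has $(s,k)<Z$, so \eqref{K2} and (c) give
\[
[\rho_1,\rho_1']\ll X^{O(1)}L^2N^2|\mathcal{H}_1|^2K^2Z^2\ll X^{O(1)}N^2K^4L^{\frac12}.
\]
By (b), the frequencies $h$ belonging to a given $s$ are distinct modulo $k$. Parseval in $x$ and (c) then give
\begin{align*}
\|\rho_1\|_2^2&\ll L^2KN^2|\mathcal{H}_1|\ll X^{O(1)}N^2K^2L,\\
\|\rho_2\|_2^2&\ll L^2KN^2|\mathcal{H}_Z|\ll X^{O(1)}N^2K^2L^{\frac34},
\end{align*}
and the same bounds hold for $\rho_1'$ and $\rho_2'$. By \eqref{L2}, the three terms involving $\rho_2$ or $\rho_2'$ are $O(X^{O(1)}N^2K^4L^{\frac78})$. It follows from \eqref{CS} that
\[
|\mathcal{B}|^2\ll X^{O(1)}N^2(KL)^4L^{-\frac18}.
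\]
Since $KL\le\sqrt N$, this proves \eqref{Bbound}.

\subsection{Endgame}
Combining \eqref{RO}, \eqref{OB} and \eqref{Bbound}, we obtain
\[
\mathcal{R}\ll N^\epsilon XC\Big(\frac{\mathcal{E}}P\Big)^{\frac12}+X^{O(1)}CNL^{-\frac1{32}}.
\]
We substitute this into \eqref{SR} and use \eqref{energy}. Under \eqref{minor}, the result is
\[
\mathcal{S}\ll N^{1+\epsilon}\Big(\frac1X+\frac X{\sqrt P}+X^{O(1)}L^{-\frac1{32}}\Big).
\]
Choose $A_0$ so large that the third term in the brackets is at most $X^{-1}$. Then choose $\kappa$ small enough for all the preceding steps. We conclude that $\mathcal{S}\ll N^{1-\kappa+\epsilon}$. Together with \eqref{majorbound}, this proves Theorem~\ref{smooth}, and hence Theorem~\ref{main}. Corollary~\ref{complete} is the case $N=q$, $\alpha=a/q$, $\beta=b/q$. \qed

\appendix

\section{Estimates for Character Sums}

Let $\varpi$ be a prime, and let $f$ be a Laurent polynomial in $n$ variables $y_i$ over $\F_\varpi$. Its Newton polyhedron is the convex hull of the origin and the exponent vectors of $f$. For a face not containing the origin, the \emph{face polynomial} is the sum of the terms of $f$ whose exponents lie on that face. One calls $f$ \emph{nondegenerate} if no face polynomial has a critical point in $(\overline{\F}_\varpi^\times)^n$.

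\begin{lemma}[Adolphson--Sperber \cite{AS89}, Denef--Loeser \cite{DL91}]\label{AS}
If $f$ is nondegenerate and its Newton polyhedron has dimension $n_0$, then
\[
\sum_{y\in(\F_\varpi^\times)^n}e\Big(\frac{f(y)}\varpi\Big)\ll\varpi^{\,n-\frac{n_0}2},
\]
where the implied constant depends only on the polyhedron.
\end{lemma}

The cited papers prove this for $n_0=n$. The general case follows by an invertible monomial change of variables.

Given $A_1,A_2\in\F_\varpi^\times$, define for $x,x'\in\F_\varpi^\times$
\begin{equation}\label{kernel}
\mathcal{K}_\varpi(x,x')\coloneqq\sum_{\substack{z,z'\in\F_\varpi^\times\\z-z'=1}}e\Big(\frac{A_1\overline{xz}-A_2\overline{x'z'}}\varpi\Big),
\end{equation}
and put $\mathcal{K}_\varpi(x,x')=0$ if $xx'=0$.

\begin{lemma}\label{character}
We have $\mathcal{K}_\varpi(x,x')\ll\sqrt\varpi$ and $\|\mathcal{K}_\varpi\|_{\mathrm{op}}\le\varpi$. Moreover, for all integers $s,s',h,h'$,
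\[
\mathcal{T}\coloneqq\sum_{x,x'\in\F_\varpi}\mathcal{K}_\varpi(x,x')\overline{\mathcal{K}_\varpi(x-s,x'-s')}\,e\Big(\frac{hx+h'x'}\varpi\Big)\ll\varpi^2(ss',\varpi).
\]
All implied constants are absolute.
\end{lemma}

\begin{proof}
With $y=z/z'$ we have $\bar z=1-\bar y$ and $\overline{z'}=y-1$. So $\mathcal{K}_\varpi(x,x')$ is a unit multiple of a Kloosterman sum with the term $y=1$ omitted, and the first claim is Weil's bound. It also gives the third claim when $\varpi\mid ss'$. The matrix $\mathcal{K}_\varpi$ is a product of two submatrices of the Fourier matrix, each of norm at most $\sqrt\varpi$, up to permutations of rows and columns. This proves the second claim.

Now let $\varpi\nmid ss'$. We detect the linear relations between the variables by additive characters. This gives $\varpi^4\mathcal{T}=\sum e(f/\varpi)$, where
\begin{align*}
f={}&\sum_{j=1}^2(-1)^{j-1}\Big(\frac{A_1}{x_jz_j}-\frac{A_2}{x_j'z_j'}+m_j(z_j-z_j'-1)\Big)\\
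&+\mu(x_1-x_2-s)+\mu'(x_1'-x_2'-s')+hx_1+h'x_1'.
\end{align*}
The eight variables $x_j,x_j',z_j,z_j'$ run over $\F_\varpi^\times$, and the four \emph{multipliers} $m_1,m_2,\mu,\mu'$ run over $\F_\varpi$. We split the sum according to which multipliers vanish. Suppose that $j_1$ of $m_1,m_2$ and $j_2$ of $\mu,\mu'$ vanish. We delete the terms containing them and are left with a toric sum in $n=12-j_1-j_2$ variables. It suffices to show that each such sum is $O(\varpi^6)$.

\emph{Nondegeneracy.} A face not containing the origin is obtained by assigning real weights $\mathrm{w}$ to the variables in such a way that every monomial of $f$ has weight at most $1$. The face polynomial $f_{\mathrm{w}}\ne0$ consists of the terms of weight $1$. Each surviving multiplier is itself a monomial of $f$, because $ss'\ne0$ in $\F_\varpi$. It therefore has weight at most $1$.

Suppose that $f_{\mathrm{w}}$ has a critical point on the torus. Then no variable occurs in exactly one term of $f_{\mathrm{w}}$, since all nonzero exponents are $\pm1$.

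Assume that $1/(x_jz_j)$ occurs in $f_{\mathrm{w}}$. Then so does $m_jz_j$, the only other monomial containing $z_j$. Hence
\[
\mathrm{w}(z_j)=1-\mathrm{w}(m_j)\ge0,\qquad\mathrm{w}(x_j)=-1-\mathrm{w}(z_j)\le-1.
\]
The other monomials that can contain $x_j$ are $\mu x_j$ and $x_j$, and these have weight at most $0$. So $x_j$ occurs in exactly one term, a contradiction. The same argument excludes $1/(x_j'z_j')$.

Considering $z_j$ and $z_j'$, we see next that $m_jz_j$ and $m_jz_j'$ do not occur, and then that $m_j$ does not occur. Considering $x_2$ excludes $\mu x_2$. If any of the monomials $\mu x_1$, $\mu$, $x_1$ occurs, then all three do. This is impossible, as $\mathrm{w}(\mu)=\mathrm{w}(x_1)=1$ gives $\mathrm{w}(\mu x_1)=2$. The primed monomials are excluded in the same way. Thus $f_{\mathrm{w}}=0$, which is absurd, and $f$ is nondegenerate.

\emph{Dimension.} The span of the exponent vectors contains the coordinate vector of each surviving multiplier. It contains that of $z_j$ and $z_j'$ if $m_j$ survives, that of $x_1$ and $x_2$ if $\mu$ survives, and that of $x_1'$ and $x_2'$ if $\mu'$ survives. It always contains the exponents of $x_jz_j$ and $x_j'z_j'$. So each of the four pairs $(x_j,z_j)$, $(x_j',z_j')$ contributes $2$ to the dimension, unless both of its multipliers vanish, in which case it contributes at least $1$. Hence $n_0\ge n-j_1j_2$. As $j_1,j_2\le2$, we have
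\[
n-\frac{n_0}2\le\frac{12-j_1-j_2+j_1j_2}2\le6.
\]
Only finitely many polyhedra arise, so Lemma~\ref{AS} completes the proof.
\end{proof}

\begin{thebibliography}{KLMS20}

\bibitem[ALM22]{ALM22} K. Aggarwal, W. H. Leung, and R. Munshi, \emph{Short second moment bound and subconvexity for $\mathrm{GL}(3)$ $L$-functions}, arXiv:2206.06517.

\bibitem[AS89]{AS89} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. \textbf{130} (1989), 367--406.

\bibitem[BM15]{BM15} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem[DL91]{DL91} J. Denef and F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. \textbf{106} (1991), 275--294.

\bibitem[GL06]{GL06} D. Goldfeld and X. Li, \emph{Voronoi formulas on $\mathrm{GL}(n)$}, Int. Math. Res. Not. (2006), Art. ID 86295.

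\bibitem[HB78]{HB78} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem[HW21]{HW21} X. He and M. Wang, \emph{Discorrelation of multiplicative functions with nilsequences and its application on coefficients of automorphic $L$-functions}, arXiv:2110.11699.

\bibitem[JL21]{JL21} Y. Jiang and G. L\"u, \emph{The generalized Bourgain--Sarnak--Ziegler criterion and its application to additively twisted sums on $\mathrm{GL}_m$}, Sci. China Math. \textbf{64} (2021), 2207--2230.

\bibitem[Jut96]{Jut96} M. Jutila, \emph{The additive divisor problem and its analogs for Fourier coefficients of cusp forms. I}, Math. Z. \textbf{223} (1996), 435--461.

\bibitem[Kim03]{Kim03} H. H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with appendices by D. Ramakrishnan and by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

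\bibitem[KL23]{KL23} I. Kaneko and W. H. Leung, \emph{Non-linear additive twists of $\mathrm{GL}_3$ Hecke eigenvalues}, arXiv preprint (2023).

\bibitem[KLMS20]{KLMS20} E. Kowalski, Y. Lin, Ph. Michel, and W. Sawin, \emph{Periodic twists of $\mathrm{GL}_3$-automorphic forms}, Forum Math. Sigma \textbf{8} (2020), e15.

\bibitem[KMS22]{KMS22} S. Kumar, K. Mallesham, and S. K. Singh, \emph{Non-linear additive twists of $GL(3)\times GL(2)$ and $GL(3)$ Maass forms}, Monatsh. Math. \textbf{199} (2022), 315--361.

\bibitem[LR12]{LR12} K. Liu and X. Ren, \emph{On exponential sums involving Fourier coefficients of cusp forms}, J. Number Theory \textbf{132} (2012), 171--181.

\bibitem[Mil06]{Mil06} S. D. Miller, \emph{Cancellation in additively twisted sums on $\mathrm{GL}(n)$}, Amer. J. Math. \textbf{128} (2006), 699--729.

\bibitem[MS06]{MS06} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $\mathrm{GL}(3)$}, Ann. of Math. \textbf{164} (2006), 423--488.

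\bibitem[Mun13]{Mun13} R. Munshi, \emph{Shifted convolution sums for $GL(3)\times GL(2)$}, Duke Math. J. \textbf{162} (2013), 2345--2362.

\bibitem[MV74]{MV74} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem[Pit01]{Pit01} N. J. E. Pitt, \emph{On cusp form coefficients in exponential sums}, Q. J. Math. \textbf{52} (2001), 485--497.

\bibitem[Ven10]{Ven10} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\end{thebibliography}

\end{document}
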